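\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}

\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\bP{{\mathbb P}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\I{{\mathcal I}}
\def\N{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\X{{\mathfrak X}}
\def\CC{{\mathfrak C}}
\def\hh{{\mathfrak h}}
\def\HH{\mathrm{H}}
\def\CH{\mathrm{CH}}
\def\pr{\mathrm{pr}}
\def\eps{{\varepsilon}}
\def\om{{\omega}}
\def\Om{{\Omega}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\bs}{\boldsymbol}

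\begin{document}

\title[Standard conjectures for toric bundles]
{Arithmetic standard conjectures for toric bundles over
arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the hard Lefschetz and Hodge index conjectures of Gillet and
Soul\'e, in every codimension, for smooth projective toric bundles
over a regular arithmetic surface. The polarization may be any
arithmetically ample hermitian line bundle; its metric is not rescaled
and is not assumed to have any symmetry. Both statements are obtained
in mixed form, for products of different line bundles.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

\noindent
Let $\X$ be a regular scheme which is projective and flat over $\Z$,
and let $L$ be an ample line bundle on $\X$. Gillet and Soul\'e
\cite{GS3} conjectured that, for a suitable metric on $L$,
multiplication by $\wh{c}_1(\ov{L})$ on the real arithmetic Chow ring
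of $\X$ satisfies the hard Lefschetz and Hodge index theorems. The
strong form of the conjecture asks for this whenever $\ov{L}$ is
arithmetically ample. For arithmetic surfaces it is the theorem of
Faltings \cite{Fa} and Hriljac \cite{Hr}. Moriwaki \cite{Mo} proved
the index inequality for divisors in any dimension, and Yuan and Zhang
\cite{YZ} proved its mixed version. Our goal is to establish the
strong form, in all codimensions and for mixed products, when $\X$ is
a toric bundle over an arithmetic surface. There is no restriction on
the number field, on the genus or the reduction of the surface, or on
the smooth projective toric fiber.

In higher codimension, K\"unnemann \cite{Ku} settled the case of
projective space, and K\"unnemann and Maillot \cite{KM} treated
cellular varieties with suitably rescaled metrics. Takeda \cite{Tk}
related the conjectures to those of Grothendieck and to the height
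pairing. Kresch and Tamvakis \cite{KT} proved them for the Grassmannian
of lines with its natural metric. Rescaling the metric adds a large
multiple of the classical Hodge-Riemann form to the quadratic form
which has to be positive, so that no estimate of the latter is needed.
For a given metric one must prove an actual inequality, which involves
harmonic forms that cannot be computed. We show that this quadratic
form is convex along plurisubharmonic families of metrics, and we bound
it from below at torus invariant metrics. We then use the small
sections of $\ov{L}$ to choose the invariant metric from which to start.

We set up notation in \S \ref{prelims} and record there the mixed
Hodge theory that we need. In \S \ref{harm} the conjectures are reduced
to the positivity of a quadratic form $Q$ on primitive cohomology, and
the convexity of $Q$ is proved in \S \ref{variation}. Section
\ref{invariant} contains an integral formula for arithmetic
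intersection numbers and the lower bound for invariant metrics.
Arbitrary metrics are treated in \S \ref{arbitrary}, and the main
result is Theorem \ref{mainthm} in \S \ref{final}.

\section{Preliminary definitions}
\label{prelims}

\subsection{Arithmetic Chow rings}
\label{chow}
Let $K$ be a number field of degree $\delta$. Let $\X$ be a regular
scheme, projective and flat over $\cO_K$, whose generic fiber is
geometrically connected of dimension $d$. The manifold $X=\X(\C)$ has
one component $X_\sigma$ for each embedding $\sigma:K\to\C$. We write
$\int_X$ for the {\em average} of the integrals over these components.
Put $d'=\partial$ and $d''=\frac{i}{2\pi}\dbar$, so that $dd^c=d'd''$.

Let $\wh{\CH}(\X)_\R$ be the real arithmetic Chow ring of \cite{GS1,
GS3}. Its elements are pairs formed by a cycle with real coefficients
and a Green current, modulo the real span of the usual relations. Any
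$(p,p)$-form $\eta$ used to define an arithmetic class is understood to
be real and to satisfy $F_\infty^*\eta=(-1)^p\eta$, where $F_\infty$ is
complex conjugation. The classes $a(\eta)=(0,\eta)$ make up the kernel
of the map to $\CH(\X)_\R$. If $\om(x)$ denotes the curvature form of
a class $x$, then
\[
\om(a(\eta))=dd^c\eta \qquad\text{and}\qquad
x\cdot a(\eta)=a(\om(x)\wedge\eta).
\]
We set $\eps=a(1)$, so that $\eps^2=0$. By Dirichlet's unit theorem,
$a(f)\in\R\eps$ for every locally constant function $f$. We normalize
the degree map by $\deg=(2/\delta)\wh{\deg}$, which gives $\deg
a(\eta)=\int_X\eta$. Multiplying the squared norm of a hermitian line
bundle by $e^{-f}$ adds $a(f)$ to its first Chern class.

A line bundle $\ov{L}$ with a smooth metric is {\em arithmetically
ample} if $L$ is ample, $c_1(\ov{L})$ is a K\"ahler form, and every
horizontal subvariety of $\X$ has positive height. Zhang \cite{Z}
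proved that in this case $H^0(\X,L^n)$ is spanned by sections of
supremum norm less than one, for all large $n$.

The following notation is used throughout. Given $p\geq 0$ with $2p\leq
d+1$, and classes $\ell_0,\ldots,\ell_k\in\wh{\CH}^1(\X)_\R$ whose
curvature forms $\om_0,\ldots,\om_k$ are K\"ahler, we put
\[
k=d+1-2p,\qquad \wh{\Om}=\ell_1\cdots\ell_k,\qquad
\Om=\om_1\cdots\om_k,\qquad q(x)=(-1)^p\deg(\wh{\Om}\,x^2).
\]

\subsection{Mixed Hodge theory}
\label{mixed}
Let $\kappa_{a,b}=i^{a-b}(-1)^{(a+b)(a+b-1)/2}$. Suppose that $\om$ is
a positive constant $(1,1)$-form on $\C^d$, and that $\Phi$ is a
product of $d-a-b$ such forms. Timorin \cite{Ti} proved the following
two statements.

\medskip

(T1) Multiplication by $\Phi$ is an isomorphism
$\Lambda^{a,b}\to\Lambda^{d-b,d-a}$.

\medskip

(T2) If $0\neq\beta\in\Lambda^{a,b}$ and $\om\,\Phi\,\beta=0$, then
$\kappa_{a,b}\,\Phi\,\beta\,\ov{\beta}>0$.

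\medskip
\noindent
Dinh and Nguy\^en \cite[Thms.\ A, B]{DN} proved the same statements for
K\"ahler classes in the cohomology of a compact K\"ahler manifold. The
next lemma is a variant of their argument. Let $\B^{a,b}$ be the space
of smooth exact $(a,b)$-forms on a compact K\"ahler manifold of
dimension $d$. Recall that a closed form of pure type which is $d$-,
$\partial$-, or $\dbar$-exact is $\partial\dbar$-exact.

\begin{lemma}
\label{exact}
If $\Psi$ is a product of $d+1-a-b\geq 0$ K\"ahler forms, then
multiplication by $\Psi$ is a bijection $\B^{a,b}\to\B^{d+1-b,d+1-a}$.
Its inverse depends smoothly on parameters.
\end{lemma}
\begin{proof}
We may assume that $\Psi=\om\Phi$ has at least one factor. By (T2) and
compactness, there are constants $c_1,c_2>0$ such that
\begin{equation}
\label{pointwise}
|\beta|^2\,\mathrm{vol}\leq c_1|\Psi\beta|^2\,\mathrm{vol}
+c_2\,\kappa_{a,b}\,\Phi\,\beta\,\ov{\beta}
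\end{equation}
for all $(a,b)$-forms $\beta$; compare \cite[Prop.\ 2.2]{DN}. If
$\beta$ is exact, the last term has integral zero. Hence $\Psi$ is
injective, with closed range, on the $L^2$-closure of $\B^{a,b}$.

If $v\neq 0$ is a real covector and $v\wedge\beta=0$, then
$\beta\ov{\beta}=0$. Thus (\ref{pointwise}) shows that the operator
$\beta\mapsto(d\beta,\nabla(\Psi\beta))$ has injective symbol. In
particular, a closed current $\beta$ of type $(a,b)$ is smooth whenever
$\Psi\beta$ is smooth.

Suppose that an $L^2$-form $\gamma$ of type $(b-1,a-1)$ annihilates
$\Psi\B^{a,b}$. Then $\Psi\,dd^c\gamma=0$, so $dd^c\gamma$ is smooth,
and it vanishes by injectivity in type $(b,a)$. Therefore $\gamma$
annihilates $\B^{d+1-b,d+1-a}$. It follows that every form in the
latter space equals $\Psi\beta$ for some $\beta$ in the closure of
$\B^{a,b}$, and such a $\beta$ is smooth and exact. Finally, the
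elliptic estimate shows that $\Psi$ is an isomorphism between the
closures of the two spaces in each Sobolev norm. This gives the last
assertion.
\end{proof}

\begin{lemma}
\label{vertical}
If $\eta$ is a real $(p-1,p-1)$-form with $\om_0\Om\,dd^c\eta=0$, then
$(-1)^p\int_X\Om\,\eta\,dd^c\eta\geq 0$, with equality only if
$dd^c\eta=0$.
\end{lemma}
\begin{proof}
The form $\om_0\Om\,\partial\eta$ is closed and $\partial$-exact. By
Lemma \ref{exact}, there is a $\beta'\in\B^{p,p-1}$ such that
$\beta=\partial\eta-\beta'$ satisfies $\om_0\Om\beta=0$. Since $\beta'$
is $\partial\dbar$-exact, Stokes' theorem gives
\[
(-1)^p\int_X\Om\,\eta\,dd^c\eta=
\frac{\kappa_{p,p-1}}{2\pi}\int_X\Om\,\partial\eta\,\dbar\eta=
\frac{\kappa_{p,p-1}}{2\pi}\int_X\Om\,\beta\,\ov{\beta}.
\]
Now apply (T2).
\end{proof}

\subsection{Arithmetic surfaces and toric bundles}
\label{bundles}
Let $\CC$ be a scheme as in \S \ref{chow} with $d=1$, and let
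$C=\CC(\C)$. Choose a K\"ahler form $\nu$ on $C$ of constant curvature,
with area one on each component and $F_\infty^*\nu=-\nu$. Let $R^1$ be
the space of those $y\in\wh{\CH}^1(\CC)_\R$ with $\om(y)=e(y)\nu$ for
some real number $e(y)$. We have $\deg(\eps y)=e(y)$, so we can fix
$h\in R^1$ with $e(h)=1$ and $\deg(h^2)=0$.

Every closed point of $\CC$ lies on a horizontal curve, and the class
group of such a curve is finite. Hence $\CH^2(\CC)_\R=0$, and therefore
$\wh{\CH}^2(\CC)_\R=\R\,\eps h$. We obtain a graded ring
\[
R=\R\oplus R^1\oplus\R\,\eps h,\qquad R^1=\R h\oplus N\oplus\R\eps,
\]
which maps onto $\CH(\CC)_\R$. Here $N$ is the orthogonal complement of
$h$ and $\eps$. The Hodge index theorem of \cite{Fa, Hr} states that
the intersection pairing is negative definite on $N$. For
$y=eh+n+b\eps$ with $e>0$ and $n\in N$, define
\[
\hh(y)=\frac{\deg(y^2)}{2e(y)}=b+\frac{\deg(n^2)}{2e}.
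\]
This function is concave, and $\hh(y+b\eps)=\hh(y)+b$.

Let $Z$ be a smooth projective toric scheme over $\Z$ with torus
$\mathbb{G}_m^r$, and let $Y=Z(\C)$. Fix line bundles $P_1,\ldots,P_r$
on $\CC$, and write $P^m=\bigotimes_j P_j^{m_j}$ for $m\in\Z^r$. From
now on,
\[
\pi:\X\to\CC
\]
denotes the {\em toric bundle} with fiber $Z$ associated to the torsor
$\Spec\bigoplus_mP^m$. Thus $d=r+1$. Each ray $\rho$ of the fan gives a
divisor $D_\rho$ on $\X$. The character $\chi^m$ is a rational section
of $\pi^*P^{-m}$ with divisor $\sum_\rho\langle m,\rho\rangle D_\rho$.
We omit $\pi^*$ from the notation for classes and forms.

\section{Harmonic classes}
\label{harm}

\subsection{The arithmetic Chow ring of $\X$}
\label{structure}
Put $\A=\wh{\CH}(\X)_\R$. The scheme $Z$ has a torus stable
decomposition into affine cells. Their closures are transverse
intersections $D^\tau=\prod_{\rho\in\tau}D_\rho$, whose classes form a
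basis of $\HH^*(Y,\R)$; see \cite[\S 5.2]{Fu}. Hence $\X$ is filtered
by vector bundles over $\CC$, and the $D^\tau$ generate $\CH(\X)_\R$
over $\CH(\CC)_\R$. We lift these generators by evaluating them at
arithmetic divisors $\wh{D}_\rho$, as is done with Schubert polynomials
in \cite[\S 4.2]{Ta}. Every $x\in\A$ can then be written as
\begin{equation}
\label{expand}
x=\sum_\tau y_\tau\wh{D}^\tau+a(\eta),\qquad y_\tau\in R.
\end{equation}

Let $[x]$ be the cohomology class of $\om(x)$. Denote the image and the
kernel of the map $x\mapsto[x]$ by $\HH=\bigoplus\HH^p$ and $\N$. By
the Leray-Hirsch theorem, the classes $D^\tau$ and $\nu D^\tau$ form a
basis of $\HH$, and $\HH^p\cong\HH^{p,p}(X_\sigma,\R)$ for each
$\sigma$. So Poincar\'e duality and the theorems of \cite{DN} hold in
$\HH$. Since $\eps x=a(\om(x))$, we have $\eps\N=0$, and $\eps
x\mapsto[x]$ identifies $\eps\A$ with $\HH$. Moreover,
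\begin{equation}
\label{closedpot}
dd^c\eta=0\quad\Longrightarrow\quad a(\eta)\in\eps\A.
\end{equation}
Indeed, modulo the images of $\partial$ and $\dbar$, such an $\eta$ is
a sum of forms $f\om(x)$ with $f$ locally constant.

\begin{prop}
\label{nilpart}
{\em (a)} Multiplication by $\wh{\Om}$ induces a bijection
\[
\N^p/\eps\A^{p-1}\longrightarrow\N^{d+1-p}/\eps\A^{d-p}.
\]

\noindent
{\em (b)} If $x\in\N^p$ and $\ell_0\wh{\Om}x\in\eps\A$, then $q(x)\geq
0$, with equality only if $x\in\eps\A$.
\end{prop}
\begin{proof}
The elements of $\N$ are the classes (\ref{expand}) with all $y_\tau\in
N$. For $n\in N$ we have $n\cdot a(\eta)=0$ and $nR^1\subset\R\eps h$.
Hence $nx$ modulo $\eps\A$ depends only on the restriction of $[x]$ to
a fiber $Y$. Also,
\[
\deg(nn'x)=\deg(nn')\int_Y[x]\qquad\text{for } n,n'\in N.
\]
The first term of (\ref{expand}) is therefore detected by pairing with
$N\A$, and the second one modulo $\eps\A$ by $\om(x)=dd^c\eta$. This
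gives an isomorphism
\[
\N^p/\eps\A^{p-1}\cong
\left(N\otimes\HH^{p-1,p-1}(Y,\R)\right)\oplus\B^{p,p}_\R,
\]
where the subscript refers to the conventions of \S \ref{chow}. The
decomposition is compatible with multiplication by the $\ell_i$, and it
is orthogonal for $q$. On the first summand, both claims follow from
\cite{DN} applied to $Y$, because $k=r-2(p-1)$ and $N$ is negative
definite. On the second they follow from Lemmas \ref{exact} and
\ref{vertical}.
\end{proof}

\subsection{A quadratic form on primitive cohomology}
\label{reduction}

\begin{defn}
A class $\xi\in\HH^p$ is {\em primitive} for $(\ell_1,\ldots,\ell_k)$
if $[\Om]\,\xi=0$. A class $x\in\A^p$ is {\em harmonic} if
$\wh{\Om}x\in\eps\A$.
\end{defn}

By Proposition \ref{nilpart}(a), each primitive $\xi$ has a harmonic
lift $x$, which is unique modulo $\eps\A$. As $\eps\wh{\Om}x=0$, the
number
\[
Q(\xi;\ell_1,\ldots,\ell_k)=q(x)
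\]
does not depend on the lift. The form $\alpha=\om(x)$ satisfies
$\Om\alpha=0$. By (T2), the top degree forms
\[
\mu_i=(-1)^p\alpha^2\prod_{1\leq j\leq k,\ j\neq i}\om_j,
\qquad 1\leq i\leq k,
\]
are nonnegative. Their masses $\int_X\mu_i$ depend only on cohomology
classes, and are positive when $\xi\neq 0$.

\begin{prop}
\label{reduce}
Assume that $Q(\xi;\ell_1,\ldots,\ell_k)>0$ for every $p$, all
arithmetically ample $\ell_i$, and all primitive $\xi\neq 0$. Then for
all arithmetically ample $\ell_0,\ldots,\ell_k$, the map
$\wh{\Om}:\A^p\to\A^{d+1-p}$ is bijective, and $q$ is positive definite
on the kernel of $\ell_0\wh{\Om}$ in $\A^p$.
\end{prop}
\begin{proof}
By \cite{DN}, the map
\begin{equation}
\label{hl}
[\om_0\Om]:\HH^{p-1}\to\HH^{d+1-p}
\end{equation}
is bijective. Suppose that $\ell_0\wh{\Om}x=0$, and choose
$\zeta\in\HH^{p-1}$ with $[\om_0\Om]\zeta=[\Om][x]$. Then $\zeta$ is
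primitive for $(\ell_0,\ell_0,\ell_1,\ldots,\ell_k)$; let $y$ be a
harmonic lift of it. The class $\xi=[x-\ell_0y]$ is primitive for
$(\ell_1,\ldots,\ell_k)$; let $x_0$ be a harmonic lift of it. We have
\[
x-\ell_0y=x_0+z,\qquad z\in\N^p,\qquad \ell_0\wh{\Om}z\in\eps\A.
\]
The two terms on each side are $q$-orthogonal, since
$\ell_0\wh{\Om}x=0$ and $\eps\N=0$. Therefore
\[
q(x)=Q(\zeta;\ell_0,\ell_0,\ell_1,\ldots,\ell_k)
+Q(\xi;\ell_1,\ldots,\ell_k)+q(z).
\]
All three terms are nonnegative. If they vanish, then $y$, $x_0$, and
$z$ lie in $\eps\A$, and hence so does $x$. The injectivity of
(\ref{hl}) then forces $x=0$.

This proves the second assertion, which implies that $\wh{\Om}$ is
injective. By (\ref{hl}) and Proposition \ref{nilpart}(a), the map
$\wh{\Om}$ is surjective modulo $\eps\A^{d-p}$. The primitive subspace
of $\HH^p$ has dimension $\dim\HH^p-\dim\HH^{p-1}$, so the harmonic
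classes form a space of dimension $\dim\HH^p=\dim\eps\A^{d-p}$. Thus
$\wh{\Om}$ maps this space onto $\eps\A^{d-p}$.
\end{proof}

\subsection{Variation of the metrics}
\label{variation}
Let $\Sigma$ be the strip of complex numbers $s$ with
$t=\mathrm{Re}(s)\in[0,1]$. We regard a smooth family of functions
$f_t$ on $X$ as a function $f$ on $X\times\Sigma$.

\begin{prop}
\label{convex}
Let $\xi$ be primitive. For $1\leq i\leq k$, let $f_{i,t}$ be a smooth
family with $f_{i,0}=0$, such that each $\ell_{i,t}=\ell_i+a(f_{i,t})$
has K\"ahler curvature. Put $Q(t)=Q(\xi;\ell_{1,t},\ldots,\ell_{k,t})$.

\smallskip
\noindent
{\em (a)} The function $Q(t)$ is smooth, and
$Q'(t)=\sum_i\int_X\dot{f}_{i,t}\,\mu_{i,t}$.

\smallskip
\noindent
{\em (b)} If the forms $\wt{\om}_i=\om_i+dd^cf_i$ are semipositive on
$X\times\Sigma$, then $Q(t)$ is convex.
\end{prop}
\begin{proof}
Let $x$ be a harmonic lift of $\xi$ at $t=0$, with curvature $\alpha$.
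The form $\Om_t\alpha$ is exact, so Lemma \ref{exact} gives a smooth
family $\gamma_t$, with $\gamma_0=0$, such that
$\alpha_t=\alpha+dd^c\gamma_t$ satisfies $\Om_t\alpha_t=0$. By
(\ref{closedpot}), the class $x_t=x+a(\gamma_t)$ is harmonic at time
$t$. When we differentiate $\deg(\wh{\Om}_tx_t^2)$, the term
$2\int_X\dot{\gamma}_t\Om_t\alpha_t$ vanishes, and (a) follows.

Adding $\tau t^2$ to each $f_i$ changes $Q(t)$ by a fixed multiple of
$\tau t^2$. In proving (b) we may therefore assume that the
$\wt{\om}_i$ are positive. On $X\times\Sigma$, put
$\wt{\Om}=\wt{\om}_1\cdots\wt{\om}_k$ and
$\wt{\alpha}=\alpha+dd^c\gamma$. Changing one factor at a time, we
write $Q(t)-Q(0)$ as the fiber integral of a form whose $dd^c$ is
$(-1)^p\wt{\Om}\wt{\alpha}^2$. Hence
\begin{equation}
\label{second}
\frac{i}{8\pi}\,Q''(t)\,ds\wedge d\ov{s}=
(-1)^p\int_X\wt{\Om}\,\wt{\alpha}^2.
\end{equation}

The form $\wt{\Om}\wt{\alpha}$ vanishes on every fiber, so
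\[
\wt{\Om}\wt{\alpha}=ds\wedge\psi+d\ov{s}\wedge\ov{\psi}
+i\,ds\wedge d\ov{s}\wedge\psi'
\]
for families of forms $\psi,\psi'$ on $X$. Since $\Om\alpha=0$, this
form is $dd^c$-exact on $X\times\Sigma$. Comparing coefficients of
$ds$, we see that $\psi$ is closed and $\dbar$-exact on each fiber.

Fix $s$. By Lemma \ref{exact}, there is a $\beta\in\B^{p-1,p}$ with
$\om_0(\psi+\Om\beta)=0$. Along the fiber over $s$, set
\[
\alpha'=\wt{\alpha}+ds\wedge\beta+d\ov{s}\wedge\ov{\beta}
+i\,ds\wedge d\ov{s}\wedge\beta',
\]
where $\beta'$ is real of type $(p-1,p-1)$. By (T1) for $\om_0\Om$, we
can choose $\beta'$ so that $\om_0$ also kills the coefficient of
$ds\wedge d\ov{s}$ in $\wt{\Om}\alpha'$. Then
\[
(\om_0+i\,ds\wedge d\ov{s})\,\wt{\Om}\,\alpha'=0,
\]
and (T2) in dimension $d+1$ gives $(-1)^p\wt{\Om}\alpha'^2\geq 0$. The
difference $\wt{\Om}\alpha'^2-\wt{\Om}\wt{\alpha}^2$ is $ds\wedge
d\ov{s}$ times a linear combination of the exact forms
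$\psi\ov{\beta}$, $\ov{\psi}\beta$, and $\Om\beta\ov{\beta}$. Thus
(\ref{second}) is nonnegative.
\end{proof}

Suppose that the classes $\ell_i+a(f_i)$ have K\"ahler curvature and
that $f_i\geq c$ for a constant $c$. Part (a), applied to the linear
path, gives
\begin{equation}
\label{monotone}
Q(\xi;\ell_1+a(f_1),\ldots,\ell_k+a(f_k))\geq
Q(\xi;\ell_1,\ldots,\ell_k)+c\sum_i\int_X\mu_i.
\end{equation}

\section{Invariant metrics}
\label{invariant}

\subsection{Invariant forms}
\label{invforms}
Give each $P_j$ a metric whose class $\wh{P}_j$ lies in $R^1$. Let
$\chi_1,\ldots,\chi_r$ be the coordinate characters, and put
$u_j=\log\|\chi_j\|^2$. The metrics reduce the structure group of $X\to
C$ to the compact torus $T=(S^1)^r$, and they define a connection whose
horizontal spaces are annihilated by the forms $d'u_j$ and $d''u_j$.

Let $\I$ be the algebra of smooth $T$-invariant forms on $Y$. On the
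open orbit, an invariant form is a polynomial in the $d'u_j$ and
$d''u_j$ whose coefficients are functions of $u\in\R^r$. Let $\iota'_j$
and $\iota''_j$ be the contractions dual to these generators. They are
contractions with smooth vector fields on $Y$, and so preserve $\I$.

The connection allows us to view $\I[\nu]=\I\oplus\I\nu$ as an algebra
of forms on $X$. More generally, a $T$-invariant form on $X$ is a form
on $C$ with values in $\I$. Since $dd^cu_j=e(\wh{P}_j)\nu$ on the open
part of $X$, we have
\begin{equation}
\label{dX}
d'_X=d'_C+d'_Y+\nu\sum_je(\wh{P}_j)\iota''_j,\qquad
d''_X=d''_C+d''_Y-\nu\sum_je(\wh{P}_j)\iota'_j.
\end{equation}

Given a form $\eta$ on $X$, write its average over $T$ as
$\eta_0+\eta_1+\eta_2\nu$ according to the degree along $C$, and define
\[
\Pi\eta=\int_C\eta_0\,\nu+\Big(\int_C\eta_2\,\nu\Big)\nu\ \in\ \I[\nu].
\]
The projection $\Pi$ is $\I[\nu]$-linear. It preserves integrals,
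types, and the reality conditions of \S \ref{chow}. By (\ref{dX}) and
Stokes' theorem on $C$, it commutes with $d'_X$ and $d''_X$.

\subsection{Computing arithmetic intersections}
\label{symbols}
Let $\cS$ be the tensor product of $R$ with the algebra of invariant
forms on the open orbit of $Y$. We write $d',d''$ for $d'_Y,d''_Y$, and
define derivations of $\cS$ by
\[
D'=d'+\sum_j(\wh{P}_j-u_j\eps)\,\iota''_j,\qquad
D''=d''-\sum_j(\wh{P}_j-u_j\eps)\,\iota'_j,\qquad
E=\sum_jd'u_j\wedge\iota''_j.
\]
A direct computation gives
\begin{equation}
\label{ident}
D'^2=-\eps E,\qquad ED''-D''E=D',\qquad \eps D''^2=0.
\end{equation}
In addition, $D'D''+D''D'$ acts on forms of type $(a,b)$ as
multiplication by $(a-b)\eps$. In particular, $D'D''$ is a real
operator on forms of type $(a,a)$.

Let $D$ be a real combination of the $D_\rho$, and let $f(u)$ be an
invariant Green function for $D$ on $Y$. Locally on $Y$, the function
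$f$ is the sum of a linear form in $u$ and a smooth function. For $y\in
R^1$, we call $z=y+(D,f)\in\A^1$ a {\em special class}, and we define
its {\em symbol} to be
\begin{equation}
\label{symbol}
\bs{z}=y+\eps f+D'D''f=
y+\sum_j\frac{\partial f}{\partial u_j}\wh{P}_j
+\Big(f-\sum_ju_j\frac{\partial f}{\partial u_j}\Big)\eps+d'd''f.
\end{equation}
For $\gamma=\gamma_0+\gamma_1\nu\in\I[\nu]$, put
$\bs{\gamma}=\gamma_0+\gamma_1h$. The symbol of $a(\gamma)$ is
\[
\bs{a}(\gamma)=\eps\bs{\gamma}+D'D''\bs{\gamma}.
\]
An {\em invariant class} is a homogeneous class $x=F+a(\gamma)$, where
$F$ is a polynomial in special classes and $\gamma\in\I[\nu]$. We fix
such an expression, and obtain the symbol $\bs{x}$ by substitution.

The homomorphism which sends $h$ to $\nu$ and kills $\eps$ and $N$
takes $\bs{x}$ to $\om(x)$, by (\ref{dX}). For $\bs{s}\in\cS$, let
$\int\bs{s}$ denote the integral over $Y$ of the coefficient of $\eps
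h$. For products of divisors, the next result is a form of the height
formulas of Burgos Gil, Philippon, and Sombra \cite{BPS} and of
Hultberg \cite{Hu}.

\begin{prop}
\label{formula}
Let $x,x'$ be invariant classes and let $F$ be a polynomial in special
classes, with $Fxx'\in\A^{d+1}$. Then
$\deg(Fxx')=\int\bs{F}\bs{x}\bs{x}'$.
\end{prop}
\begin{proof}
All symbols, and the elements $D''\bs{\gamma}$, lie in the subalgebra
\[
\cS_0=R\otimes\I+\sum_j u_j\,\eps R\otimes\I.
\]
The $u_j$ have logarithmic singularities, so Stokes' theorem gives
$\int D'\bs{s}=\int D''\bs{s}=0$ for $\bs{s}\in\cS_0$.

The operator $E$ preserves $\I$. Indeed, in a toric chart with
coordinates $t_j$, it is a constant multiple of
$\sum_j(dt_j/t_j)\wedge\iota(\ov{t}_j\partial/\partial\ov{t}_j)$. If a
term of an invariant form contains $d\ov{t}_j$ but not $dt_j$, then its
coefficient has weight one under rotation of $t_j$, and hence is $t_j$
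times a smooth function.

For a special class $z$ and $\gamma\in\I[\nu]$, the identities above
imply that
\begin{equation}
\label{closed}
D'\bs{z}=0,\qquad \eps D''\bs{z}=0,\qquad
D'\bs{a}(\gamma)=-\eps D''E\bs{\gamma}.
\end{equation}
Let $w=F_0+F_1a(\gamma')$, where $F_0,F_1$ are polynomials in special
classes and $\gamma'\in\I[\nu]$. Integrating by parts twice, we get
\[
\int(D'D''\bs{\gamma})\,\bs{w}=\int D''\bs{\gamma}\;D'\bs{w}
=-\int D''\big(\eps\,\bs{\gamma}\,\bs{F}_1\,D''E\bs{\gamma}'\big)=0.
\]
Consequently
\begin{equation}
\label{apart}
\int\bs{a}(\gamma)\,\bs{w}=\int_X\gamma\wedge\om(w)=\deg(a(\gamma)\,w).
\end{equation}

It remains to treat a product of $r+2$ special classes. By
(\ref{apart}), the difference of the two sides does not depend on the
Green functions. It is therefore a linear form on the part of degree
$r+2$ of the symmetric algebra on $R^1\oplus\bigoplus_\rho\R D_\rho$.
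This form vanishes on the multiples of the following elements.

\smallskip
(i) The element $\sum_jm_j\wh{P}_j+\dv(\chi^m)$. With $f=-\langle
m,u\rangle$, both the class and its symbol are zero.

\smallskip
(ii) A product of divisors $D_\rho$ with empty intersection. Here we
choose Green functions whose supports have no common point, and both
products are zero.

\smallskip
(iii) A product $yy'$ with $y,y'\in R^1$. Such a product is a multiple
of $\eps h=a(\nu)$ in $R$, and both sides reduce to the same integral
of curvature forms.

\smallskip
\noindent
Modulo $R^1$, the relations (i) and (ii) present the ring
$\HH^*(Y,\R)$, which vanishes in polynomial degrees above $r$. Hence
the multiples of (i)--(iii) span everything in degree $r+2$.
\end{proof}

\subsection{A lower bound}
\label{lower}
Let $z$ be a special class with K\"ahler curvature. By (\ref{symbol})
we have $\bs{z}=\lambda+\varpi$, where $\lambda$ is a function of $u$
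with values in $R^1$ and $\varpi=d'd''f$. As
$\om(z)=e(\lambda)\nu+\varpi$, we see that $e(\lambda)>0$ and that
$\varpi$ is a K\"ahler form on $Y$. Define $G_z=\hh(\lambda)$. This is
an integrable function on $X$.

\begin{prop}
\label{euler}
If $\ell_1,\ldots,\ell_k$ are special and $\xi$ is primitive, then
\[
Q(\xi;\ell_1,\ldots,\ell_k)\geq\sum_{i=1}^k\int_XG_{\ell_i}\,\mu_i.
\]
\end{prop}
\begin{proof}
We may assume that $k\geq 1$. Take the $\wh{D}_\rho$ to be special. By
(\ref{expand}), a harmonic lift of $\xi$ has the form $x=F+a(\gamma)$,
with $F$ a polynomial in special classes. Applying $\Pi$ to the
equation $\Om\,\om(x)=0$ and using Lemma \ref{exact}, we find that
$dd^c\gamma=dd^c\Pi\gamma$. By (\ref{closedpot}), we may replace
$\gamma$ with $\Pi\gamma$. Thus $x$ is invariant, and $\alpha=\om(x)$
and the $\mu_i$ lie in $\I[\nu]$.

Write $\bs{\ell}_i=\lambda_i+\varpi_i$,
$\bs{\Om}=\bs{\ell}_1\cdots\bs{\ell}_k$, and
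$\Phi=\varpi_1\cdots\varpi_k$. Only a finite dimensional subspace of
$N$ occurs in our symbols. Choose an orthogonal basis $\{n_a\}$ of it
with $n_a^2=-\eps h$. If the subspace is zero, adjoin one such vector
to $R$ formally, and take all its coefficients below to be zero. Since
$\Om\alpha=0$, we have
\[
\bs{\Om}\bs{x}\equiv\sum_an_a\psi_a\pmod{\eps\cS}
\]
for real forms $\psi_a\in\I$. By (\ref{closed}),
$D'(\bs{\Om}\bs{x})\in\eps\cS$, so the $\psi_a$ are closed. For any
monomial $F'$ of degree $p-1$ in the $\wh{D}_\rho$, Proposition
\ref{formula} gives
\[
-\int_Y\psi_a\wedge\om(F')=\deg(\wh{\Om}\,x\,n_aF')=0.
\]
Hence each $\psi_a$ is exact. Lemma \ref{exact} on $Y$ provides real
exact $(p-1,p-1)$-forms $\beta_a$, invariant by uniqueness, such that
\begin{equation}
\label{corrected}
\varpi_1(\psi_a+\Phi\beta_a)=0.
\end{equation}

Put $\bs{x}'=\bs{x}+\sum n_a\beta_a$ and
$\bs{\Om}^0=\prod_i(\bs{\ell}_i-G_{\ell_i}\eps)$. The forms
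$2\psi_a\beta_a+\Phi\beta_a^2$ are exact, so Proposition \ref{formula}
yields
\[
q(x)=(-1)^p\int\bs{\Om}\,\bs{x}'^2
=(-1)^p\int\bs{\Om}^0\bs{x}'^2+\sum_i\int_XG_{\ell_i}\,\mu_i.
\]
We claim that the coefficient of $\eps h$ in
$(-1)^p\bs{\Om}^0\bs{x}'^2$ is nonnegative at every point of the open
orbit. At such a point, the definition of $\hh$ shows that
\[
\bs{\ell}_i-G_{\ell_i}\eps=
e_ih+\sum_a\Big(b_{ia}n_a+\frac{b_{ia}^2}{2e_i}\eps\Big)+\varpi_i
\]
for real numbers $e_i>0$ and $b_{ia}$. Write
$\bs{x}'\equiv\bs{\alpha}+\sum n_ax_a$ modulo $\eps$, where
$\bs{\alpha}$ is $\alpha$ with $\nu$ replaced by $h$. The multiples of
$\eps$ in $\bs{x}'$ do not contribute, because $\Om\alpha=0$. A term in
$\eps h$ arises either from one $\eps$ and one $h$, or from two equal
factors $n_a$. The coefficient in question is therefore the sum over
$a$ of the corresponding coefficients of
$(-1)^p\bs{\Om}_a(\bs{\alpha}+n_ax_a)^2$ at $\tau=0$, where
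\[
\bs{\Om}_a=\prod_{i=1}^k\Big(e_ih+b_{ia}n_a+
\Big(\frac{b_{ia}^2}{2e_i}+\tau\Big)\eps+\varpi_i\Big).
\]
It suffices to treat each of these for $\tau>0$.

The subring generated by $h$, $n_a$, and $\eps$ embeds in the algebra
of constant forms on $\C^2$ by
\[
h\mapsto i\,dt_1\wedge d\ov{t}_1,\qquad
\eps\mapsto i\,dt_2\wedge d\ov{t}_2,\qquad
n_a\mapsto\frac{i}{\sqrt{2}}(dt_1\wedge d\ov{t}_2+dt_2\wedge d\ov{t}_1).
\]
In this way the factors of $\bs{\Om}_a$, as well as
$\bs{\ell}=h+\eps+\varpi_1$, become positive $(1,1)$-forms on
$\C^{r+2}$. By (\ref{corrected}), the form
$\bs{\ell}\,\bs{\Om}_a(\bs{\alpha}+n_ax_a)$ is a multiple of $\eps$. By
(T1) on the subspace $t_2=0$, we can add a real multiple of $\eps$, of
type $(p,p)$, to $\bs{\alpha}+n_ax_a$ so that this form vanishes. The
addition does not change $\bs{\Om}_a(\bs{\alpha}+n_ax_a)^2$, again
because $\Om\alpha=0$. Since $k=r+2-2p$, the claim follows from (T2).
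\end{proof}

\section{Arithmetically ample metrics}
\label{arbitrary}

\subsection{A scaling lemma}
\label{scaling}
Let $V=\bigoplus_{m\in I}V_m$ be an orthogonal decomposition of a
Euclidean space, with projections $\pr_m$ and dimensions $r_m>0$. For
an operator $B$ on $V$ and $J\subset I$, let $B_J$ be the compression
of $B$ to $V_J=\bigoplus_{m\in J}V_m$.

\begin{lemma}
\label{scale}
Let $B$ be positive definite, with $\det B_J\geq 1$ for all $J$. Then
there is an operator $W=\sum w_m\pr_m$ with
$\|W\|\leq\frac{1}{2}\Tr((\log B)^2)$ such that
$A=\log(e^{-W/2}Be^{-W/2})$ satisfies
\[
w_m+\frac{1}{r_m}\Tr(\pr_mA)\geq -1\qquad\text{for all } m\in I.
\]
\end{lemma}
\begin{proof}
On the orthant where all $w_m\leq 0$, consider the function
\[
\Theta(w)=\tfrac{1}{2}\Tr(W^2)-\tfrac{1}{2}\Tr(A^2)+\Tr W.
\]
Let $a_1\geq a_2\geq\cdots$ be the eigenvalues of $A$, and let $b_1\geq
b_2\geq\cdots\geq 0$ be those of $-W$. For $t>0$, put $J=\{m\ |\
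-w_m\geq t\}$. The interlacing inequalities give
\[
\sum_{j:\,b_j\geq t}a_j\ \geq\ \log\det (e^A)_J
\ =\ \log\det B_J+\sum_{j:\,b_j\geq t}b_j\ \geq\ \sum_{j:\,b_j\geq t}b_j.
\]
Integrating over $t$, we obtain $\sum a_jb_j\geq\sum b_j^2$. Hence
$\Tr(A^2)\geq\Tr(W^2)$, by the Cauchy-Schwarz inequality.

It follows that $\Theta(w)\leq\Tr W$, so $\Theta$ attains its maximum
on the orthant. At a maximum point we have $\Tr W\geq\Theta(0)$, which
gives the bound on $W$. All partial derivatives are nonnegative there.
Since $\frac{1}{2}d\Tr(A^2)=\Tr(Ae^{-A}d(e^A))=-\Tr(A\,dW)$, we have
\[
\partial\Theta/\partial w_m=r_mw_m+\Tr(\pr_mA)+r_m.\qedhere
\]
\end{proof}

\subsection{Lattices of sections}
\label{lattices}
Fix an arithmetically ample $\ov{L}$ on $\X$. We can write
$L=\pi^*M\otimes\cO(D)$, where $D$ is a combination of the $D_\rho$
which is ample on the fibers, with polytope $\Delta$. Give $M$ a metric
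with class $\wh{M}\in R^1$. We have
\[
V_n:=H^0(\X,L^n)=\bigoplus_{m\in n\Delta\cap\Z^r}V_{n,m},\qquad
V_{n,m}=H^0(\CC,M^n\otimes P^m).
\]
Put $y_{n,m}=n\wh{M}+\sum m_j\wh{P}_j$ and $e_m=e(y_{n,m})$. If $v$ is
a vertex of $\Delta$, then $M\otimes P^v$ is the restriction of $L$ to
a section of $\pi$. So all the bundles $M^n\otimes P^m$ are ample, and
$e_m/n$ lies between two positive constants. We take $n$ large. Then
$V_{n,m}$ has rank $d_m=e_m+1-g$ over $\cO_K$, where $g$ is the genus,
and rank $r_m=\delta d_m$ over $\Z$. All estimates below are uniform in
$m$.

On each component $C_\sigma$, choose a basis $\{s_{m,j}\}$ of the
holomorphic sections of $M^n\otimes P^m$ which is orthonormal for
$d_m\int_{C_\sigma}|s|^2\nu$. Put $\phi_m=\sum_j|s_{m,j}|^2$. We claim
that
\begin{equation}
\label{bergman}
\|\phi_m-1\|_{C^2}=O(n^{-l})\qquad\text{for every } l.
\end{equation}
On $C_\sigma$, our bundle is the $e_m$-th power of a fixed bundle with
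curvature $\nu$, twisted by a unitary flat bundle, and the twists vary
in a compact family. By \cite[Thm.\ 1.1]{DLM}, the Bergman function has
a complete asymptotic expansion in every $C^j$ norm, uniformly over
such a family. The coefficients are universal polynomials in the
curvatures and their covariant derivatives, so here they are constants.
As $\phi_m$ has mean value one, (\ref{bergman}) follows.

Fix a smooth $F_\infty$-invariant volume element $dv$ on $X$, of mass
one on each component. For $s=\sum s_m\in V_n\otimes\C$, the four norms
\begin{equation}
\label{norms}
\Big(\int_X|s|^2dv\Big)^{1/2},\qquad \sup_X|s|,\qquad
\max_m\sup_C|s_m|,\qquad \Big(\sum_m\int_C|s_m|^2\nu\Big)^{1/2}
\end{equation}
agree up to factors $e^{O(n)}$. The first two, and the last two, agree
up to a power of $n$, by the bound on the Bergman function. To compare
the middle two, replace the metric of $L$ by an invariant one, and
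recover $s_m$ from $s$ by integration over $T$. It follows from Zhang's
theorem that $V_{n,m}$ is spanned by sections of supremum norm
$e^{O(n)}$.

Define $b_m\in\R$ by requiring the lattice $V_{n,m}$ to have covolume
one for the quadratic form $e^{b_m}d_m\int_C|s|^2\nu$.

\begin{lemma}
\label{covolume}
We have $-O(n)\leq b_m\leq\hh(y_{n,m})+o(n)$.
\end{lemma}
\begin{proof}
The lower bound follows from Hadamard's inequality. Let
$e^{-\chi(n,m)}$ be the Gram determinant of $V_{n,m}$ for
$\int_C|s|^2\nu$. Then $b_m=\chi(n,m)/r_m-\log d_m$, so we must show that
\begin{equation}
\label{hs}
\chi(n,m)\leq\wh{\deg}(y_{n,m}^2)+o(n^2).
\end{equation}
Along the multiples of a fixed pair $(n_0,m_0)$, this holds with
equality by the arithmetic Hilbert-Samuel theorem \cite{GS2}.

Let $j$ be large and $m'\in j\Delta\cap\Z^r$. Multiply $V_{n,m}$ by a
nonzero element of $V_{j,m'}$ of supremum norm $e^{O(j)}$. The image
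can be completed to a sublattice of finite index in $V_{n+j,m+m'}$ by
adding $O(j)$ vectors of norm $e^{O(n+j)}$. Hadamard's inequality gives
\begin{equation}
\label{shift}
\chi(n,m)\leq\chi(n+j,m+m')+O(j(n+j)).
\end{equation}
Given $0<\tau<1$, choose $n_0$ so that $(\tau n_0/2)\Delta$ contains a
unit cube. Choose $j\in[\tau n,\tau n+n_0]$ with $n+j=tn_0$ for an
integer $t$. Then $j/t\geq\tau n_0/2$, so $m+j\Delta$ contains a point
$tm_0$ with $m_0\in n_0\Delta\cap\Z^r$. There are finitely many such
$m_0$. Hence (\ref{shift}) proves (\ref{hs}) up to an error $O(\tau
n^2)$, and $\tau$ is arbitrary.
\end{proof}

\subsection{A path from an invariant metric}
\label{path}
The family constructed next is a small perturbation of a Bergman
geodesic, a device which is familiar from the work of Donaldson
\cite{Do} and Phong and Sturm \cite{PS}. Its initial point is provided
by Lemma \ref{scale}.

\begin{prop}
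\label{geodesic}
Let $\ov{L}$ be arithmetically ample, with class $\ell$. There is a
constant $c>0$ with the following property. For all large multiples $n$
of a fixed integer, there are a special class $z$ and a smooth family
of functions $f_t$, $0\leq t\leq 1$, with $f_0=0$, such that

\smallskip
\noindent
{\em (a)} $\om(z)+dd^cf$ is semipositive on $X\times\Sigma$ and
K\"ahler on each fiber;

\smallskip
\noindent
{\em (b)} $n\ell=z+a(f_1)+a(\varphi)$ for a smooth function
$\varphi\geq cn$;

\smallskip
\noindent
{\em (c)} $G_z+\Pi\dot{f}_0\geq -o(n)$, uniformly on $X$.
\end{prop}
\begin{proof}
Choose $n_0$ such that $V_{n_0}$ is spanned by sections of supremum
norm less than one and generates $\bigoplus_tV_{tn_0}\otimes\Q$. Then
there is a $c>0$ such that, for $n$ divisible by $n_0$, the space
$V_n\otimes\Q$ is spanned by lattice vectors of length at most one for
the form
\[
\|s\|_1^2=e^{2cn}\int_X|s|^2dv.
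\]
Equip $V_n\otimes\R$ with the inner product
$\langle s,s\rangle=\sum_me^{b_m}d_m\int_C|s_m|^2\nu$, and define $B$
by $\|s\|_1^2=\langle B^{-1}s,s\rangle$. For any set $J$ of weights,
the lattice $\bigoplus_{m\in J}V_{n,m}$ has covolume one. It is a
quotient of $V_n$, and the quotient of $\|\cdot\|_1^2$ is given by the
operator $(B_J)^{-1}$. By Hadamard's inequality, $\det B_J\geq 1$.

Let $W$ and $A$ be given by Lemma \ref{scale}. By (\ref{norms}) and
Lemma \ref{covolume} we have $\|\log B\|=O(n)$, and therefore
\begin{equation}
\label{poly}
\|A\|\leq\|W\|+\|\log B\|=O(n^{d+2}).
\end{equation}
Put $v_m=w_m-b_m$, and define
\[
\psi=\log\sum_me^{v_m+\langle m,u\rangle},\qquad
\theta_m=e^{v_m+\langle m,u\rangle-\psi},\qquad
z=n\wh{M}+(nD,\psi).
\]
The $\theta_m$ are smooth on $X$ and sum to one, and $z$ is the class
of a metric $|\cdot|_z$ on $L^n$. By (\ref{symbol}), its symbol is
$\lambda+\varpi$, where
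\[
\lambda=\sum_m\theta_m\big(y_{n,m}+(v_m-\log\theta_m)\eps\big),\qquad
\varpi=\sum_m\theta_m\,d'\log\theta_m\wedge d''\log\theta_m.
\]
Here $\varpi$ is a Fubini-Study form on $Y$, so
$\om(z)=\sum\theta_me_m\nu+\varpi$ is K\"ahler. The concavity of $\hh$
and Lemma \ref{covolume} give
\begin{equation}
\label{roof}
G_z\geq\sum_m\theta_m\big(\hh(y_{n,m})+v_m\big)
\geq\sum_m\theta_mw_m-o(n).
\end{equation}

The decomposition $V_n\otimes\C=\bigoplus_\sigma H^0(X_\sigma,L^n)$ is
orthogonal for $\|\cdot\|_1^2$ and for $\|s\|_0^2=\langle
e^{-W}s,s\rangle$. On each summand, the sections $e^{v_m/2}s_{m,j}$
form an orthonormal basis for $\delta\|\cdot\|^2_0$. In this basis,
$\delta\|\cdot\|^2_1$ is given by the corresponding block of $e^{-A}$.
Choose a second orthonormal basis $\{s_j\}$ which diagonalizes this
block, with eigenvalues $e^{-a_j}$. On $X_\sigma$, set
\[
F_t=\log\sum_je^{ta_j}|s_j|_z^2.
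\]
The form $\om(z)+dd^cF$ is semipositive on $X\times\Sigma$, being the
pullback of the Fubini-Study form by the holomorphic map
$(x,s)\mapsto[e^{sa_j/2}s_j(x)]$. We also have
\begin{equation}
\label{endpoint}
z+a(F_1)=n\ell+a\Big(\log\sum_je^{a_j}|s_j|^2_{\ov{L}^n}\Big),\qquad
\log\sum_je^{a_j}|s_j|^2_{\ov{L}^n}\leq-2cn+O(\log n),
\end{equation}
by the polynomial bound on the Bergman function of $\ov{L}^n$.

At the other end, $F_0=\log\sum\theta_m\phi_m$. On $X$ we have
\[
dd^c\theta_m=\theta_m\big(e_m\nu-\om(z)
+d'\log\theta_m\wedge d''\log\theta_m\big).
\]
Together with the formula for $\varpi$ and the Cauchy-Schwarz
inequality, this shows that $\sum|dd^c\theta_m|$ and $\sum|d\theta_m|$
are bounded in the metric $\om(z)$, independently of $n$ and of the
$v_m$. Moreover, $\om(z)\geq\nu$. Thus (\ref{bergman}) implies that
\begin{equation}
\label{small}
|F_0|+|dd^cF_0|_{\om(z)}=O(n^{-l})\qquad\text{for every } l.
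\end{equation}

Put $\tau=n^{-d-3}$ and $f_t=(1-\tau)(F_t-F_0)$. Then
\[
\om(z)+dd^cf=(1-\tau)\big(\om(z)+dd^cF\big)
+\big(\tau\,\om(z)-(1-\tau)\,dd^cF_0\big).
\]
The last term is a K\"ahler form on $X$ by (\ref{small}), which proves
(a). As $|F_1-F_0|\leq\|A\|$, the bounds (\ref{poly}) and (\ref{small})
show that $f_1-F_1=o(1)$. So (b) follows from (\ref{endpoint}).

The same bounds give $\dot{f}_0=\sum_ja_j|s_j|_z^2+o(1)$. Expand this
sum in the basis $e^{v_m/2}s_{m,j}$. Averaging over $T$ removes the
terms with two different weights, and integration over $C$ removes the
remaining off-diagonal terms. Hence
\[
\Pi\dot{f}_0=\sum_m\frac{\theta_m}{r_m}\Tr(\pr_mA)+o(1).
\]
Adding (\ref{roof}) and using Lemma \ref{scale}, we obtain (c).
\end{proof}

\subsection{The standard conjectures}
\label{final}

\begin{thm}
\label{mainthm}
Let $\X$ be a smooth projective toric bundle over a regular arithmetic
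surface, as in {\em \S \ref{bundles}}, with $\dim\X=d+1$. Suppose that
$0\leq 2p\leq d+1$, and put $k=d+1-2p$. Let $\ell_0,\ldots,\ell_k$ be
the first Chern classes of any arithmetically ample hermitian line
bundles on $\X$.

\smallskip
\noindent
{\em (a)} Multiplication by $\ell_1\cdots\ell_k$ is an isomorphism
\[
\wh{\CH}^p(\X)_\R\longrightarrow\wh{\CH}^{d+1-p}(\X)_\R.
\]

\noindent
{\em (b)} If $x\in\wh{\CH}^p(\X)_\R$ is nonzero and
$\ell_0\ell_1\cdots\ell_k\,x=0$, then
\[
(-1)^p\,\wh{\deg}(\ell_1\cdots\ell_k\,x^2)>0.
\]
\end{thm}
\begin{proof}
By Proposition \ref{reduce}, it is enough to show that
$Q(\xi;\ell_1,\ldots,\ell_k)>0$ for every primitive $\xi\neq 0$. In
this case $k\geq 1$, and the number $S=\sum_i\int_X\mu_i$ formed with
$\ell_1,\ldots,\ell_k$ is positive.

Apply Proposition \ref{geodesic} to each $\ell_i$, with the same $n$
and $c$, to obtain $z_i$ and $f_{i,t}$. Let $Q(t)$ and $\mu_{i,t}$ be
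formed with the classes $z_i+a(f_{i,t})$. The $\mu_{i,t}$ have total
mass $n^{k-1}S$. We saw in the proof of Proposition \ref{euler} that
$\mu_{i,0}\in\I[\nu]$, so applying $\Pi$ to a function does not change
its integral against $\mu_{i,0}$. Propositions \ref{convex},
\ref{euler}, and \ref{geodesic}(c) now give
\[
Q(1)\geq Q(0)+Q'(0)\geq
\sum_i\int_X\big(G_{z_i}+\Pi\dot{f}_{i,0}\big)\,\mu_{i,0}
\geq-o(n)\,n^{k-1}S.
\]
By Proposition \ref{geodesic}(b) and (\ref{monotone}),
\[
n^kQ(\xi;\ell_1,\ldots,\ell_k)\geq Q(1)+cn\cdot n^{k-1}S
\geq(c-o(1))\,n^kS.
\]
Letting $n$ tend to infinity, we conclude that
$Q(\xi;\ell_1,\ldots,\ell_k)\geq cS>0$.
\end{proof}

When all the $\ell_i$ are equal, Theorem \ref{mainthm} is the strong
form of the conjectures of Gillet and Soul\'e for $\X$.

\begin{example}
Let $\X$ be the fiber product over $\CC$ of the projective bundles
$\bP(\cO\oplus P_j)$ for $1\leq j\leq r$. The primitive subspace of
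$\HH^p$ has dimension $\binom{d}{p}-\binom{d}{p-1}$, which is positive
whenever $2p\leq d$. So the form $Q$ is nontrivial in every codimension
up to the middle one. Taking $\CC=\bP^1_\Z$ and all $P_j$ trivial, we
obtain both conjectures for every arithmetically ample metric on
$(\bP^1_\Z)^d$.
\end{example}

\end{document}
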